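\documentclass[english,notitlepage]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{result}{Result}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Oh}{\mathrm O}
\newcommand{\Op}{\mathrm{Op}_h}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\lh}{|\log h|}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

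\title[Quantum unique ergodicity without dynamical assumptions]{Quantum unique ergodicity without dynamical assumptions for random potentials in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators $-h^2\Delta+V$ on an arbitrary closed connected Riemannian manifold of dimension $n$, where $V$ is a Gaussian random potential that does not depend on $h$ and has a prescribed finite number of derivatives. If $n$ is large compared to that number, we prove that quantum unique ergodicity holds almost surely at energies above $\max V$: all eigenfunctions equidistribute on the energy surface, at a polynomial rate and on balls of polynomially small radius. Nothing is assumed about the curvature or the classical flow. In particular, the normalized semiclassical trace formula holds for spectral windows that shrink arbitrarily fast.
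\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and problem}
Let $M$ be a closed connected smooth Riemannian manifold of dimension $n$, and consider a Schr\"odinger operator and its Hamiltonian,
\[
P(h)=-h^2\Delta+V,\qquad p(x,\xi)=|\xi|^2+V(x).
\]
For $E>\max V$, let $\mu_E$ be the Liouville probability measure on $p^{-1}(E)$. Suppose that $V$ is smooth and that $\rho_h\geq0$ is a bump function of width $h^\delta$ centered at $E$, with $0<\delta<\frac12$. Then K\"uster's functional calculus for $h$-dependent functions \cite{Ku} gives
\begin{equation}\label{eq:ratio}
\frac{\tr\big[\Op(b)\,\rho_h(P(h))\big]}{\tr\rho_h(P(h))}\longrightarrow\int b\,d\mu_E\qquad\text{as }h\to0,\quad b\in C_c^\infty(T^*M).
\end{equation}
That calculus was built as a tool for quantum ergodicity in shrinking spectral windows \cite{KR}, and it leads to the question how thin the window can be. The strongest conceivable answer is that there is no restriction at all, because every single eigenfunction is equidistributed. This property is called \emph{quantum unique ergodicity} (QUE).

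QUE fails for $V=0$ on the round sphere and on flat tori, and it is usually associated with strongly chaotic classical dynamics, as in the conjecture of Rudnick and Sarnak \cite{RS}. In this paper we show that it can also have a different origin. For every $k$, and on \emph{every} closed connected manifold of large enough dimension, QUE holds above $\max V$ for almost every $V$ with respect to a Gaussian measure of full support on $C^k(M)$.

\subsection{Goals and methods}
Put $\Lambda=(1-\Delta)^{1/2}$, and let $\{e_j\}$ be a real orthonormal basis of $L^2(M)$ with $\Lambda e_j=\Lambda_je_j$. Fix $V_0\in C^\infty(M,\R)$ and numbers $s,\alpha$ with
\begin{equation}\label{eq:standing}
s\geq3,\qquad 0\leq\alpha\leq\tfrac12,\qquad n\geq640\,s^3 .
\end{equation}
With independent standard Gaussian variables $\omega_j$, we set
\begin{equation}\label{eq:model}
V_\omega=\sum_j\Lambda_j^{-s-n/2}\,\omega_je_j,\qquad V_h=V_0+h^\alpha V_\omega,\qquad P(h)=-h^2\Delta+V_h .
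\end{equation}
For each integer $k<s$, the field $V_\omega$ is almost surely in $C^k(M)$, and its law has full support there. The main case is $\alpha=0$, in which the potential is chosen once and for all. We write $V=\lim_{h\to0}V_h$ and define $p$ and $\mu_E$ with this $V$.

The mechanism we exploit is scattering by the tiny part of the potential that oscillates on the scale of the wavelength. This part contains a band-limited white noise $W$, which broadens energy levels by an amount
\[
\Gamma\asymp h^{2s+2\alpha}.
\]
A wave is scattered by $W$ only after a time of order $h/\Gamma$, far beyond the Ehrenfest time. In high dimension, however, $\Gamma$ is still much larger than the mean level spacing $h^n$.

Our first goal is to control the resolvent of $P_0=P(h)-W$ at distance $\Gamma$ from the real axis. A wave that leaves a point crosses many independent bumps of the potential. We show that the phases it acquires there prevent it from refocusing.

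Our second goal is to show that scattering by $W$ makes \emph{every} state in a window much thinner than $\Gamma$ isotropic in the momentum variable. For this we perturb $P(h)$ by a complex multiple of an observable, and prove that the resolvent stays bounded. The estimate for $P_0$ allows us to replace the Gaussian coefficients of $W$ by free semicircular variables. The free problem reduces to a positive integral operator on $M$, which we bound by a variant of Boltzmann's $H$-theorem. Finally, an isotropic measure that is invariant under the Hamiltonian flow is the Liouville measure, whether or not the flow is ergodic.

\subsection{Summary of main results}
The first two results prepare the third one, and we state them in abridged form. We assume \eqref{eq:standing} throughout. An event has \emph{overwhelming probability} if its complement has probability $\Oh(h^\infty)$.

\begin{result}[Theorem \ref{thm:local}]
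Let $\Re z$ lie above the maximum of the potential, and let $\Gamma\leq\Im z\leq1$. With overwhelming probability, the microlocalized kernel of $(P_0-z)^{-1}$ agrees with a Euclidean Green function up to $\Oh(h^{c-n})$, uniformly on $M\times M$, where $c>0$.
\end{result}

Call a symbol \emph{anisotropic} if it has mean zero on each sphere $\{\xi\in T_x^*M:|\xi|=r\}$.

\begin{result}[Theorem \ref{thm:iso}]
Let $a\in C_c^\infty(T^*M)$ be anisotropic, and let $\Pi$ be the spectral projection of $P(h)$ onto a window of radius $h^{2s+3/2}$ above the maximum of the potential. With overwhelming probability, $\|\Pi\,\Op(a)\,\Pi\|\leq h^c$, where $c>0$.
\end{result}

\begin{result}[Theorem \ref{thm:que}]\label{res:3}
Almost surely, for every compact interval $I\subset(\max V,\infty)$ and every compact set $\mathcal X\subset T^*M$, there are $\delta,C,N>0$ such that for all small $h$
\[
\Big|\langle\Op(b)u,u\rangle-\int b\,d\mu_E\Big|\leq Ch^\delta\|b\|_{C^N}
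\]
whenever $\supp b\subset\mathcal X$, $E\in I$, $\|u\|=1$, and $\|(P(h)-E)u\|\leq h^{2s+2}$. In particular, this holds for every normalized eigenfunction with eigenvalue $E\in I$.
\end{result}

\subsection{Applications}
Result \ref{res:3} implies \eqref{eq:ratio} for all functions $\rho_h\geq0$ whose supports shrink to $E$, as long as the denominator is not zero. No regularity of $\rho_h$ and no lower bound on the width of the window are needed. It also implies that all eigenfunctions equidistribute on all balls of radius $h^{\delta'}$, for some $\delta'>0$. See Corollary \ref{cor:trace}.

Taking $\alpha=0$, $E=0$ and $h=1/\lambda$ gives a statement about a fixed operator. For almost every positive density $m=-V$, all modes of the inhomogeneous membrane
\[
-\Delta u=\lambda^2m\,u
\]
equidistribute as $\lambda\to\infty$. Hence, if $k\geq2$ and $n\geq640(k+1)^3$, the densities with QUE are dense among all positive $C^k$ densities. On the round sphere, for example, they come arbitrarily $C^k$-close to $m=1$.

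For $\alpha>0$, the classical limit of $P(h)$ is the flow of $|\xi|^2+V_0$, with any metric and any $V_0$ we like. Choosing the round sphere and $V_0=0$, one obtains semiclassical Schr\"odinger operators that satisfy QUE although their classical flow is periodic.

\subsection{Previously known results}
If the flow is ergodic, then a density one subfamily of eigenfunctions equidistributes \cite{Sh,Ze,CdV,HMR}, but the full family need not \cite{Has}. In negative curvature, QUE is known for Hecke eigenfunctions on compact arithmetic surfaces \cite{Li}, and there are general constraints on the possible limits \cite{An,DJ}. The small-scale results of Han \cite{Han} and Hezari--Rivi\`ere \cite{HR} concern density one subfamilies and logarithmic scales. We refer to \cite{No} for a recent account.

Small $h$-dependent random perturbations of chaotic systems were studied by Eswarathasan--Rivi\`ere \cite{ER}, Ingremeau--Vogel \cite{IV}, and Moy \cite{Mo}. In particular, \cite{IV} uses independent phases along different rays to obtain pointwise bounds, an idea that we use in Section \ref{sec:local}. The earlier result closest to ours in its statement is that of Chatterjee and Galkowski \cite{CG}. They obtain QUE without dynamical assumptions after perturbing a Laplacian by an operator built from its own eigenfunctions, which is not a differential operator.

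That a weak random potential leads to the linear Boltzmann equation was proved in $\R^n$, for a given initial state and after averaging over the potential, by Erd\H os and Yau \cite{EY}. Black, Drogin and Hern\'andez \cite{BDH} approach quantum diffusion through self-consistent equations and Gaussian concentration. For Wigner matrices, the analogue of Result \ref{res:3} is proved in \cite{CES}. Our main external tool is the theorem of Bandeira, Boedihardjo and van Handel \cite{BBH} on the spectrum of Gaussian matrices. The factorization by creation operators in Section \ref{sec:windows} is in the spirit of Lehner \cite{Le}. Complex shifts of a random potential are a classical device \cite{CFS}, and our moment bound is an instance of Stein's method, compare \cite{Ch}.

\subsection{Discussion of methods and outlook}
Finite smoothness is essential for Result \ref{res:3}. For $V=0$, a stable closed geodesic carries quasimodes of width $\Oh(h^\infty)$ under a non-resonance condition \cite{Ra}, and these do not equidistribute. Our results say nothing about a given smooth operator, and in particular they do not decide the conjecture of \cite{RS}.

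The bound $n\geq640s^3$ is certainly far from optimal. It is needed only in Section \ref{sec:local}. Comparing $\Gamma$ with the level spacing suggests that, for $\alpha=0$, the mechanism works as soon as $n>2s$, but we do not prove this. It would also be natural to treat random metrics, for which the operator depends nonlinearly on the noise.

\section{Preliminaries and Background}\label{sec:prelim}

\subsection{Notation}
We fix $K\geq1$ and consider energies with $|E|\leq K$. For $K'>0$, a real potential $U$ is called \emph{$K'$-admissible} at energy $E$ if $\|U\|_{C^1}\leq K'$ and $E-U\geq1/K'$. Constants $c,C>0$ may depend on $M,V_0,s,K$ and on fixed symbols. They do not depend on $h$, on $E$, or on points of $M$. The parameter $h$ is always small.

We abbreviate ``with overwhelming probability'' by w.o.p. Such statements are uniform in all parameters, so that polynomially many of them hold simultaneously.

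We write $d(x,y)$ for the distance, $B(x,r)$ for balls, and $\|\cdot\|$ for $L^2$ norms and operator norms. The kernel of an operator $A$ is $A(x,y)$, we put $A\delta_y=A(\cdot,y)$, and $\diag A$ is multiplication by $A(x,x)$. The operator whose kernel is the product of the kernels of $A$ and $A'$ is $A\odot A'$. We write $A=\Re A+i\Im A$ with $\Re A,\Im A$ self-adjoint.

We fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. With $L=4\sqrt K$, we define the frequency cutoffs
\[
\Psi_r=\chi(h\Lambda/r),\qquad\Psi=\Psi_L,\qquad\Phi=\Psi_{13L}.
\]
The following scales are used throughout, where $c_0>0$ is a small constant:
\begin{equation}\label{eq:scales}
\begin{gathered}
q=h^{1/(40s^2)},\qquad t_1=hq^{-5},\qquad t_2=q^{12s},\qquad t_3=q^3,\qquad\ell=qt_2,\\
\Gamma=c_0h^{2s+2\alpha},\qquad\sigma^2=h^n\Gamma,\qquad\varkappa=c_0h^\alpha\ell^s .
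\end{gathered}
\end{equation}
One has $h\ll t_1\ll h^{1/2}\ll\ell\ll t_2\ll t_3$. From \eqref{eq:standing} and $(12s+1)(s+1)\leq17s^2$ we get
\begin{equation}\label{eq:numbers}
\Gamma\leq h^6,\qquad q^{n/2}\leq h^{8s},\qquad\Gamma^{-3}q^{n/2}\leq Ch^3,\qquad\frac h{\varkappa\ell}\leq Ch^{3/40}.
\end{equation}

\subsection{Semiclassical analysis}
We refer to \cite[Chapters 4 and 14]{Zw} for the following facts. We fix a quantization $\Op$ on $M$, built from a finite atlas, that maps real symbols to self-adjoint operators. Let $\Psi_h^{\rm comp}(M)$ be the class of compactly microlocalized pseudodifferential operators with an $h$-independent principal symbol. It contains $\Psi_r$ for fixed $r$, and $\Psi_r$ has rank $\Oh(h^{-n})$. Every $B\in\Psi_h^{\rm comp}(M)$ satisfies
\begin{equation}\label{eq:kernel}
|B(x,y)|\leq C_Nh^{-n}\langle d(x,y)/h\rangle^{-N}\qquad\text{for all }N.
\end{equation}
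We call $\psi=h^{n/2}B\delta_y$ a \emph{point source} at $y$. If $b$ is the principal symbol of $B$, then in normal coordinates
\begin{equation}\label{eq:source}
h^{n/2}\psi(\exp_yhZ)=(2\pi)^{-n}\int e^{iZ\cdot\xi}\,b(y,\xi)\,d\xi+\Oh(h),
\end{equation}
where the remainder is measured in Schwartz seminorms after a cutoff to the chart. Since frequencies add under multiplication,
\begin{equation}\label{eq:product}
\big\|(1-\Psi_{r''})(\Psi_ru\cdot\Psi_{r'}v)\big\|=\Oh(h^\infty)\|u\|\|v\|\qquad\text{if }r''>2r+2r'.
\end{equation}

In charts we also use the class $S_q$ of symbols with
\[
|\partial_x^\gamma\partial_\xi^{\gamma'}a|\leq C_{\gamma\gamma'}(q^3/h)^{|\gamma|}q^{-2|\gamma'|}.
\]
A symplectic dilation turns $S_q$ into the standard class $S_\delta$ with $h^{1-2\delta}=q$. Its operators are therefore uniformly bounded, and each order in the composition formula gains a factor $q$.

\subsection{Gaussian matrices}
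Let $l_1,l_2,\ldots$ be the creation operators on the full Fock space, so that $l_i^*l_j=\delta_{ij}$. The operators $l_i+l_i^*$ form a free semicircular family. For self-adjoint $d\times d$ matrices $A_0,\ldots,A_m$, where $d\geq2$, put
\begin{gather*}
X=A_0+\sum_{i\geq1}\omega_iA_i,\qquad X_{\rm free}=A_0\otimes1+\sum_{i\geq1}A_i\otimes(l_i+l_i^*),\\
\mathsf s(X)^2=\Big\|\sum_{i\geq1}A_i^2\Big\|,\qquad\mathsf v(X)^2=\sup_{\tr Y^*Y\leq1}\sum_{i\geq1}|\tr A_iY|^2 .
\end{gather*}

\begin{thm}[{\cite[Theorem 2.10]{BBH}, \cite[Theorem 4.1]{Tr}}]\label{thm:free}
There is a universal constant $C$ such that for each $t\geq0$, with probability at least $1-e^{-t^2}$, the spectrum of $X$ lies within distance
\[
C\big(\mathsf v(X)^{1/2}\mathsf s(X)^{1/2}(\log d)^{3/4}+\mathsf v(X)\,t\big)
\]
of the spectrum of $X_{\rm free}$. Moreover, $\Prob\big(\|X-A_0\|>t\,\mathsf s(X)\big)\leq2d\,e^{-t^2/2}$.
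\end{thm}

The relations $l_i^*l_j=\delta_{ij}$ also give $\|X_{\rm free}-A_0\otimes1\|\leq2\mathsf s(X)$.

\subsection{Decomposition of the potential}
Let $\{x_k\}$ be a maximal $\ell$-separated subset of $M$. Partition $M$ into sets $\Omega_k\subset B(x_k,\ell)$, and put $\phi_k=\chi(d(\cdot,x_k)/2\ell)$. With independent standard Gaussian variables $\theta_k$ and $\omega_i'$, define
\[
V_d=\varkappa\sum_k\theta_k\phi_k,\qquad W=\sum_i\omega_i'w_i,\qquad w_i=\sigma\Psi_{5L}e_i .
\]
The field $V_d$ will produce random phases. The field $W$ is the white noise from the introduction, and its covariance operator is $\cC_W=\sigma^2\Psi_{5L}^2$. Put $\Theta=\chi(h\Lambda/q^3)$.

\begin{lem}\label{lem:decomp}
If $c_0$ is small enough, then $V_h$ has the same law as a sum
\[
V_*+\Theta V_d+V_r+W
\]
of independent fields with the following properties.
\begin{enumerate}
\item $V_*-V_0$ is a combination of eigenfunctions $e_j$ with $\Lambda_j\leq2q^3/h$.
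\item $V_r$ is centered Gaussian. Its covariance satisfies $\cC_r(x,x)\leq C\Gamma q^{-6s}$, and $\cC_r(x,y)=\Oh(h^\infty)$ for $d(x,y)\geq qt_1$.
\item W.o.p., the $C^1$ norms of $V_d,V_r,W$ are at most $q$, that of $\Theta V_d-V_d$ is $\Oh(h^\infty)$, and
\begin{equation}\label{eq:sup}
\|V_r\|_\infty+\|W\|_\infty\leq h^{-1/10}\Gamma^{1/2}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The covariance of $V_h$ is $\cC=h^{2\alpha}\Lambda^{-2s-n}$, so $\cC_W\leq\frac12\cC$ for small $c_0$. The supports of the $\phi_k$ have bounded overlap. By interpolation between integer Sobolev orders,
\[
\Big\|\Lambda^{s+n/2}\sum_kc_k\phi_k\Big\|^2\leq C\ell^{-2s}\sum_k|c_k|^2 .
\]
Hence the covariance $\cC_d$ of $V_d$ also satisfies $\cC_d\leq\frac12\cC$ for small $c_0$. The operators
\[
\cC_r=(1-\Theta^2)(\cC-\cC_W),\qquad\cC_*=\Theta(\cC-\cC_W-\cC_d)\Theta
\]
are therefore non-negative, and $\cC=\cC_*+\Theta\cC_d\Theta+\cC_r+\cC_W$. We take $V_r$ and $V_*-V_0$ to be centered Gaussian fields with these covariances. This gives (1).

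Decompose $\cC_r$ dyadically in frequency. By \eqref{eq:kernel} with semiclassical parameter $1/\nu$, the piece at frequency $\nu\geq cq^3/h$ has kernel $\Oh(h^{2\alpha}\nu^{-2s}\langle\nu d(x,y)\rangle^{-N})$. Since $qt_1\cdot q^3/h=1/q$, summation gives (2).

By Bernstein's inequality, the $C^j$ norm of the piece of $V_r$ at frequency $\nu$ has $m$-th moment at most $C_m\nu^n(h^\alpha\nu^{j-s})^m$. The same holds for $W$ with $\nu=1/h$. Summation and Markov's inequality with large $m$ give the claims in (3) on $V_r$ and $W$. Those on $V_d$ hold because $\max|\theta_k|\leq1/q$ w.o.p.\ and $\ell q^3/h\geq1/q$.
\end{proof}

From now until the end of Subsection \ref{subsec:norm}, we realize $V_h$ as in Lemma \ref{lem:decomp}, and we \emph{condition on $V_*$, assuming that it is $2K$-admissible}. We put
\[
V_1=V_*+V_d,\qquad P_1=-h^2\Delta+V_1,\qquad P_0=P_1+V_r,
\]
so that $P(h)=P_0+W+\Oh(h^\infty)$ w.o.p. Call $\theta=(\theta_k)$ \emph{moderate} if $\max|\theta_k|\leq2/q$. In that case $V_1$ is $3K$-admissible, and Lemma \ref{lem:decomp}(1) and Bernstein's inequality give
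\begin{equation}\label{eq:V1}
\|V_1\|_{C^j}\leq C_j(q^3/h)^{j-1},\qquad j\geq1 .
\end{equation}

\section{Results for the resolvent kernel}\label{sec:local}

\subsection{Technical preparations}
In this subsection $\theta$ is moderate, and $U(t)=e^{-itP_1/h}$. The first lemma says that for short times waves travel along straight lines, up to an angle of order $q$.

\begin{lem}\label{lem:prop}
Let $t_1\leq|t|\leq t_3$, $\rho=q|t|$ and $|\xi_0|\leq C$. In normal coordinates at a point $y$, let $A_0$ be the left quantization of
\[
a_0(x,\xi)=\chi(|x|/\rho)\,m\big((\xi-\xi_0)/q^2\big),
\]
cut off to the chart, where $m\in C_c^\infty(\{|\xi|<2\})$ is fixed. Then
\[
\big\|\one_{M\setminus B(\exp_y2t\xi_0,\,5\rho)}\,U(t)A_0\big\|=\Oh(h^\infty).
\]
\end{lem}

\begin{proof}
Fix $N$. Choose functions $f_1,\ldots,f_N\in C_c^\infty(\{|x|<4,\ |\xi|<4\})$ such that $f_1=1$ near $\{|x|\leq2,\ |\xi|\leq2\}$ and $f_j=1$ near $\supp f_{j-1}$. For $t'$ between $0$ and $t$, let $A_j(t')$ be the left quantization of
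\[
a_j=f_j\big((x-2t'\xi_0)/\rho,\ (\xi-\xi_0)/q^2\big).
\]
These symbols belong to $S_q$ because $\rho\geq hq^{-4}$.

We claim that $R_j=\partial_{t'}A_j+\frac ih[P_1,A_j]$ has norm $\Oh(q/|t|)$. Let $p_1$ be the full symbol of $P_1$. On $\supp a_j$ one has $\partial_\xi p_1-2\xi_0=\Oh(q^2)$. Hence $\partial_{t'}a_j+\partial_\xi p_1\cdot\partial_xa_j$ and $h\partial_x^2a_j$ lie in $(q^2/\rho)S_q=(q/|t|)S_q$. The remaining terms in the composition formula are multiples of $h^{|\gamma|-1}\partial_\xi^\gamma a_j\,\partial_x^\gamma p_1$ with $|\gamma|\geq1$. By \eqref{eq:V1} they lie in $q^{|\gamma|-3}S_q$. Since $q^{-2}\leq q/|t|$, the claim follows.

By the choice of supports, $R_jA_{j-1}=\Oh(h^\infty)$ for $j\geq2$, and $(1-A_j(0))A_0=\Oh(h^\infty)$. Put $m_j=\sup_{t'}\|(1-A_j(t'))U(t')A_0\|$. Duhamel's formula gives $m_j\leq Cq\,m_{j-1}+\Oh(h^\infty)$, so $m_N=\Oh(q^{N-1})$. Functions in the range of $A_N(t)$ are supported in the ball from the statement, and $N$ is arbitrary.
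\end{proof}

For $\Re z=E$, $0\leq\Im z\leq1$ and $\tau>0$, we introduce a truncated resolvent and its defect,
\[
Q_\tau=\frac ih\int_0^\infty\chi(t/\tau)e^{itz/h}U(t)\,dt,\qquad F_\tau=-\frac1\tau\int_0^\infty\chi'(t/\tau)e^{itz/h}U(t)\,dt .
\]
Integration by parts gives
\begin{equation}\label{eq:QF}
(P_1-z)Q_\tau=1-F_\tau .
\end{equation}
Note that $F_\tau=f((P_1-E)\tau/h)$, where $f$ ranges over a bounded set of Schwartz functions.

\begin{lem}\label{lem:three}
Let $\psi,\psi'$ be point sources and $x\in M$. Then
\begin{align}
\|\one_{B(x,q|t|)}U(t)\psi\|+|\langle U(t)\psi,\psi'\rangle|&\leq Cq^{n/2}\qquad\text{for }t_1\leq|t|\leq t_3,\label{eq:disp}\\
\|(1-\Psi)u\|+\|\Psi_{1/L}u\|&\leq C\|(P_1-E)u\|+\Oh(h^\infty)\|u\|,\label{eq:ell}\\
\|F_{t_3}\one_{B(x,qt_1/2)}\|^2&\leq Ct_1/t_3.\label{eq:smoothing}
\end{align}
\end{lem}

\begin{proof}
Let $\psi$ be based at $y$. A partition of unity in $\xi$ at scale $q^2$ writes $\psi$, up to $\Oh(h^\infty)$, as a sum of polynomially many terms $A_0\psi$ as in Lemma \ref{lem:prop}. The terms that reach $B(x,q|t|)$ at time $t$ have $\xi_0$ in a ball of radius $Cq$. By \eqref{eq:source} and Plancherel's theorem, their sum has norm $\Oh(q^{n/2})$. Since $\psi'$ is $\Oh(h^\infty)$ outside a ball of radius $q|t|$, this proves \eqref{eq:disp}.

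On the energy surface of $P_1$ one has $1/(3K)\leq|\xi|^2\leq4K$. Thus $P_1-E$ is uniformly elliptic on the microsupports of $1-\Psi$ and $\Psi_{1/L}$. By \eqref{eq:V1}, each step of the usual parametrix construction gains a factor $q^3$. This proves \eqref{eq:ell}.

For \eqref{eq:smoothing}, write $F=F_{t_3}$, $\Psi_\circ=\Psi-\Psi_{1/L}$, and $\mathcal B=B(x,qt_1/2)$. By \eqref{eq:ell}, we have $\|F(1-\Psi_\circ)\|\leq Ch/t_3$. Up to $\Oh(h^\infty)$, the operator $\Psi_\circ\one_{\mathcal B}$ is a sum of terms $A_0\Psi_\circ\one_{\mathcal B}$ with $|\xi_0|\geq1/(2L)$. Lemma \ref{lem:prop} therefore gives
\[
\one_{\mathcal B}\Psi_\circ U(t)\Psi_\circ\one_{\mathcal B}=\Oh(h^\infty)\qquad\text{for }t_1\leq|t|\leq t_3 .
\]
The operator $F^*F$ is an integral of $U(t)$ over $|t|\leq t_3$ against a function of size $\Oh(1/t_3)$. Hence $\|F\Psi_\circ\one_{\mathcal B}\|^2\leq Ct_1/t_3$.
\end{proof}

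\subsection{Pointwise estimates}
For $b\in C_c^\infty(T^*M)$ and $x=\exp_yhZ$ with $d(x,y)\leq h^{1/2}$, define
\[
g_b(x,y;z)=(2\pi)^{-n}\int_{T_y^*M}\frac{b(y,\xi)\,e^{iZ\cdot\xi}}{|\xi|^2+V_*(y)-z-i0}\,d\xi .
\]
Put $g_b=0$ for $d(x,y)>h^{1/2}$. As a function of $Z$, the integral is the convolution of a Schwartz function with the outgoing Helmholtz kernel. Therefore, uniformly for $0\leq\Im z\leq1$,
\begin{equation}\label{eq:green}
|g_b(x,y;z)|\leq C\langle d(x,y)/h\rangle^{-(n-1)/2}.
\end{equation}

\begin{thm}\label{thm:local}
Let $\Re z=E$ and $0\leq\Im z\leq1$. Let $T$ be an operator that does not depend on $\theta$ or $V_r$ and satisfies
\[
\|T\|\leq C\Gamma,\qquad\Im(z+T)\geq c\Gamma,\qquad\|\one_\Omega T\one_{\Omega'}\|=\Oh(h^\infty)\ \text{ if }d(\Omega,\Omega')\geq h^{1/2}.
\]
Put $G=(P_0-z-T)^{-1}$, and let $B,B'\in\Psi_h^{\rm comp}(M)$ have principal symbols $b,b'$. Then w.o.p.
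\[
\big|h^n(B'GB)(x,y)-g_{bb'}(x,y;z)\big|\leq Cq\qquad\text{for all }x,y\in M.
\]
\end{thm}

\begin{proof}
In Step 0 we split $G$, applied to a point source, into a direct wave, a scattered wave, and a returning wave. These are estimated in Steps 1, 2 and 3, and Step 4 combines the estimates.

\smallskip\noindent
\textbf{Step 0.}\quad We have $\|G\|\leq C/\Gamma$, so $B'GB$ has a kernel with polynomially bounded derivatives. By a net argument it suffices to treat fixed $x,y$. Then
\[
h^n(B'GB)(x,y)=\langle G\psi,\psi'\rangle,\qquad\psi=h^{n/2}B\delta_y,\quad\psi'=h^{n/2}B'^*\delta_x .
\]
Put $v=Q_{t_2}\psi$, $v'=Q_{t_3}V_rv$ and $f=F_{t_2}\psi$. Applying $P_0-z-T$ to $v-v'$ and using \eqref{eq:QF}, we find
\begin{equation}\label{eq:split}
G\psi=v-v'-Ge+Gf,\qquad e=F_{t_3}V_rv-Tv-(V_r-T)v' .
\end{equation}

\smallskip\noindent
\textbf{Step 1.}\quad We show that for moderate $\theta$,
\begin{equation}\label{eq:direct}
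\langle v,\psi'\rangle=g_{bb'}(x,y;z)+\Oh(q).
\end{equation}
By \eqref{eq:disp}, the times $t\geq t_1$ contribute $\Oh(q^{n/2}/h)$ to the left hand side.

For $t=h\tau$ with $0\leq\tau\leq q^{-5}$, use the coordinates $Z$ from \eqref{eq:source}. Apply the Euclidean propagator $e^{-i\tau(-\Delta_Z+V_*(y))}$ to the leading term of \eqref{eq:source}, and cut off to the chart. The result is concentrated in $|Z|\leq C\langle\tau\rangle$, with rapidly decaying tails. It solves $(i\partial_\tau-P_1)w=0$ up to an $L^2$ error $\Oh(h\langle\tau\rangle+\|V_d\|_\infty)$, which is $\Oh(q^{20})$. By Duhamel's formula it differs from $U(h\tau)\psi$ by $\Oh(q^{15})$.

If $d(x,y)>h^{1/2}$, it follows that $\langle U(h\tau)\psi,\psi'\rangle=\Oh(q^{15})$. If $x=\exp_yhZ$ with $d(x,y)\leq h^{1/2}$, it follows that
\[
\langle U(h\tau)\psi,\psi'\rangle=(2\pi)^{-n}\int e^{iZ\cdot\xi-i\tau(|\xi|^2+V_*(y))}(bb')(y,\xi)\,d\xi+\Oh(q^{15}).
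\]
Multiply by $ie^{i\tau z}$ and integrate over $0\leq\tau\leq q^{-5}$. The $\xi$-integral is $\Oh(\tau^{-n/2})$, so for the main term the range can be extended to infinity with an error $\Oh(q)$. This gives \eqref{eq:direct}.

\smallskip\noindent
\textbf{Step 2.}\quad We show that w.o.p.
\begin{equation}\label{eq:scattered}
\|v'\|\leq q,\qquad\|e\|\leq Cq\,\Gamma^{1/2}.
\end{equation}
The operators $Q_{t_2},Q_{t_3}$ have norm at most $1/h$. By \eqref{eq:sup} and $\Gamma^{1/2}\leq h^3$, we get $\|v'\|\leq Ch^{9/10}$ and $\|Tv\|+\|(V_r-T)v'\|\leq Ch^{4/5}\Gamma^{1/2}$.

It remains to bound $F_{t_3}V_rv$. For fixed moderate $\theta$ this is a centered Gaussian vector. Expanding $\|v\|^2$ as a double time integral and using \eqref{eq:disp}, we find $\|v\|^2\leq Ch^{-2}t_1t_2$. Write $v=\sum v_j$ according to the Voronoi cells of a maximal $qt_1/2$-separated set. The operator $F_{t_3}^*F_{t_3}$ has polynomially bounded Hilbert--Schmidt norm. Hence Lemma \ref{lem:decomp}(2) gives
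\[
\E\langle F_{t_3}V_rv_j,F_{t_3}V_rv_{j'}\rangle=\Oh(h^\infty)
\]
unless the two cells are within distance $qt_1$. Each cell has boundedly many such neighbors. By \eqref{eq:smoothing},
\[
\E\|F_{t_3}V_rv\|^2\leq C\,\frac{t_1}{t_3}\,\Gamma q^{-6s}\|v\|^2+\Oh(h^\infty)\leq C\Gamma q^{6s-13}\leq C\Gamma q^5 .
\]
All moments of the norm of a Gaussian vector are comparable, so \eqref{eq:scattered} follows.

\smallskip\noindent
\textbf{Step 3.}\quad We show that w.o.p.
\begin{equation}\label{eq:return}
|\langle Gf,\psi'\rangle|\leq q .
\end{equation}
Fix $V_r$ with $\|V_r\|_\infty\leq1$, and consider the functions
\[
X_k(\theta)=\langle G\one_{\Omega_k}f,\psi'\rangle .
\]
They are always $\Oh(\Gamma^{-1})$. Since $\ell=qt_2$, estimate \eqref{eq:disp} gives
\begin{equation}\label{eq:Xk}
|X_k(\theta)|\leq C\Gamma^{-1}q^{n/2}\qquad\text{for moderate }\theta .
\end{equation}
This takes care of the boundedly many $k$ with $d(x_k,x)<3\ell$. Let $Y$ be the sum of the other $X_k$. In the rest of this step we consider $X_k$ only for those other indices.

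Write $\E_k$ for the average over $\theta_k$. We claim that
\begin{equation}\label{eq:mean}
\E_kX_k=\Oh(h^\infty)\qquad\text{if }\max_{j\neq k}|\theta_j|\leq2/q .
\end{equation}
For $\Im\theta_k\leq0$ the potential $\varkappa\theta_k\phi_k$ is absorbing. Then $\|G\|\leq C/\Gamma$ still holds, and $U(t)$ is a contraction for $t\geq0$. Thus $X_k$ is holomorphic and $\Oh(\Gamma^{-1})$ in that half-plane, and we can shift the Gaussian integral to the line $\theta_k=u-i$, $u\in\R$. The part $|u|>1/q$ is negligible.

For $|u|\leq1/q$, put $w=G^*\psi'$. It solves
\[
(-h^2\Delta+\widetilde V+i\varkappa\phi_k-\bar z-T^*)w=\psi',
\]
where $\widetilde V$ is real and uniformly bounded, and $\psi'=\Oh(h^\infty)$ on $B(x_k,2\ell)$. Let $1\leq r<r'\leq2$. Pair the equation with $\varphi^2w$, where $\varphi$ is a cutoff with $|\nabla\varphi|\leq C/\ell$ that equals $1$ on $B(x_k,r\ell)$ and is supported in $B(x_k,\frac{r+r'}2\ell)$. The real part gives
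\[
\|\varphi h\nabla w\|\leq C\|\one_{B(x_k,r'\ell)}w\|+\Oh(h^\infty).
\]
Since $\phi_k=1$ on $\supp\varphi$, the imaginary part then gives
\[
\varkappa\|\one_{B(x_k,r\ell)}w\|^2\leq C(h/\ell+\Gamma)\|\one_{B(x_k,r'\ell)}w\|^2+\Oh(h^\infty).
\]
By \eqref{eq:numbers}, each passage to a smaller ball gains a factor $Ch^{3/40}$. Iterating, we get $\|\one_{\Omega_k}w\|=\Oh(h^\infty)$. As $X_k=\langle f,\one_{\Omega_k}w\rangle$, this proves \eqref{eq:mean}.

Now define, with the other variables fixed,
\[
Z_k=e^{\theta_k^2/2}\int_{\theta_k}^\infty(X_k-\E_kX_k)\big|_{\theta_k=u}\,e^{-u^2/2}\,du .
\]
The integral over the whole line vanishes, so for $\theta_k<0$ we may use the opposite tail. Hence $Z_k=\Oh(\Gamma^{-1})$ always. If $\max|\theta_j|\leq1/q$, then \eqref{eq:Xk} gives $|Z_k|\leq C\Gamma^{-1}q^{n/2}$. Moreover, $\theta_kZ_k-\partial_kZ_k=X_k-\E_kX_k$.

By the resolvent identity and Duhamel's formula, the derivative of $Y$ in the direction of any complex potential of supremum norm one is $\Oh(\Gamma^{-2})$. The $\phi_j$ have bounded overlap, so $\sum_j|\partial_jY|\leq C\Gamma^{-2}$. For each integer $m\geq1$, \eqref{eq:mean} and Gaussian integration by parts now yield
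\begin{align*}
\E|Y|^{2m}&=\sum_k\E\big[Z_k\,\partial_k(Y^{m-1}\overline Y{}^m)\big]+\Oh(h^\infty)\\
&\leq C_m\Gamma^{-3}q^{n/2}\,\E|Y|^{2m-2}+\Oh(h^\infty).
\end{align*}
By \eqref{eq:numbers} and induction, $\E|Y|^{2m}\leq C_mh^{3m}$. This proves \eqref{eq:return}.

\smallskip\noindent
\textbf{Step 4.}\quad The identity $\Im G=G\,\Im(z+T)\,G^*$ gives $c\Gamma\|G^*\psi'\|^2\leq|\langle G\psi',\psi'\rangle|$. Together with \eqref{eq:split} and Steps 1--3, this shows that w.o.p.
\[
\big|\langle G\psi,\psi'\rangle-g_{bb'}(x,y;z)\big|\leq Cq+Cq\,|\langle G\psi',\psi'\rangle|^{1/2}.
\]
The same estimate holds for the pair $\psi',\psi'$, and with \eqref{eq:green} it implies $|\langle G\psi',\psi'\rangle|\leq C$. The theorem follows.
\end{proof}

\section{Results for thin spectral windows}\label{sec:windows}

In the first two subsections we fix a real anisotropic symbol $a\in C_c^\infty(T^*M)$ and put
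\[
A=\Op(a),\qquad\beta=q^{1/100},\qquad\eps=\beta^{3/2},\qquad H(\zeta)=P(h)-E-i\eps\Gamma-\zeta\Gamma A .
\]
We will show that $H(\zeta)$ is invertible for all complex $\zeta$ with $|\zeta|\leq\beta$. A Neumann series gives this only for $|\zeta|\leq c\eps$. The gain from $\eps$ to $\beta$ is what implies isotropy.

\subsection{Technical preparations}
Put $W_i=\Phi w_i\Phi$, $\widetilde W=\Phi W\Phi$, and
\[
\cS[B]=\sum_iW_iBW_i=\Phi\,(\cC_W\odot\Phi B\Phi)\,\Phi .
\]
We need the following three properties:
\begin{align}
\|\cC_W\odot B\|&\leq C\sigma^2\sup|B(x,y)|,\label{eq:S1}\\
0\leq\cS[B]&\leq\sigma^2\,\Phi\diag(\Phi B\Phi)\Phi\qquad\text{if }B\geq0,\label{eq:S2}\\
\Psi\cS[\Psi B\Psi]\Psi&=\sigma^2\,\Psi\diag(\Psi B\Psi)\Psi+\Oh(h^\infty)\|B\|.\label{eq:S3}
\end{align}
The first one follows from \eqref{eq:kernel} and Schur's test. For a kernel $B(x,y)=f(x)\overline{f'(y)}$ one has $\langle(\cC_W\odot B)u,v\rangle=\langle\cC_W(\overline{f'}u),\overline fv\rangle$. Decomposing into such kernels, we obtain \eqref{eq:S2} from $0\leq\cC_W\leq\sigma^2$, and \eqref{eq:S3} from \eqref{eq:product}.

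Next we define the self-energy $\Sigma$ of the noise. Let $\varphi$ be the principal symbol of $\Phi$, and put
\begin{gather*}
\gamma(x)=\tfrac\pi2(2\pi)^{-n}\operatorname{vol}(S^{n-1})\,(E-V_*(x))^{(n-2)/2},\\
\Sigma=\Re\Big(\Phi\big(\cC_W\odot h^{-n}g_{\varphi^2}(\cdot,\cdot\,;E)\big)\Phi\Big)+i\Gamma\gamma .
\end{gather*}
Note that $c\leq\gamma\leq C$. Fix $\zeta$ with $|\zeta|\leq\beta$, and set
\[
G=(P_0-E-\Sigma-i\eps\Gamma-\zeta\Gamma A)^{-1},\qquad D=\gamma+\eps+(\Im\zeta)A .
\]
Then $D\geq c$ and
\begin{equation}\label{eq:ward}
\Im G=\Gamma\,G^*DG=\Gamma\,GDG^* .
\end{equation}
Theorem \ref{thm:local} applies to $G$ with $z=E$. If $B,B'$ have real principal symbols $b,b'$, it gives w.o.p.
\begin{equation}\label{eq:ldos}
h^n\big(B'(\Im G)B\big)(y,y)=\gamma(y)\,[bb'](y)+\Oh(q)\qquad\text{for all }y,
\end{equation}
where $[bb'](y)$ is the mean of $bb'$ over the sphere $|\xi|^2=E-V_*(y)$ in $T_y^*M$. We will use \eqref{eq:ldos} for finitely many pairs $B,B'$.

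To measure errors, we use the operator $R\geq1$ defined by
\[
R^2=1+\sum_{j\geq0,\ 2^j\Gamma\leq1}\Im(P_0-E-i2^j\Gamma)^{-1}.
\]
As a function of $P_0$, the operator $R^2$ is comparable to $1+(|P_0-E|+\Gamma)^{-1}$. In particular $\|R\|^2\leq C/\Gamma$.

\begin{lem}\label{lem:prep}
W.o.p.\ the following statements hold.
\begin{enumerate}
\item The operator $\widehat G=R^{-1}GR^{-1}$ has norm at most $C$.
\item The kernel of $\cN=\Phi R^2\Phi$ satisfies
\[
|\cN(x,y)|\leq Ch^{-n}\lh\big(\langle d(x,y)/h\rangle^{-(n-1)/2}+q\big).
\]
\item For fixed $B$ with real principal symbol, the point sources $\psi=h^{n/2}B\delta_y$ satisfy $\|G\psi\|\leq C\Gamma^{-1/2}$ and $\|(1-\Psi)G\psi\|\leq Ch^{-1/10}$. The same holds for $G^*$.
\item $H(\zeta)=G^{-1}+\cS[G]+\widetilde W+\mathfrak E$, where $\|R\,\mathfrak E\,R\|\leq Cq^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $G_0=(P_0-E-i\Gamma)^{-1}$ and $T'=G_0^{-1}-G^{-1}=\Oh(\Gamma)$. Then
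\[
G=G_0+G_0T'G_0+G_0T'GT'G_0 .
\]
Statement (1) follows from $\|R^{-1}G_0R^{-1}\|\leq C$, $\|R^{-1}G_0\|\leq C\Gamma^{-1/2}$ and $\|G\|\leq C/\Gamma$. Statement (2) follows from Theorem \ref{thm:local} with $T=0$, together with \eqref{eq:kernel} and \eqref{eq:green}.

The first bound in (3) follows from \eqref{eq:ward} and \eqref{eq:ldos}. By \eqref{eq:ell} and \eqref{eq:sup},
\[
\|(1-\Psi)u\|\leq C\|(P_0-E)u\|+Ch^{-1/10}\Gamma^{1/2}\|u\| .
\]
Taking $u=G\psi$ or $u=G^*\psi$ gives the second bound. Taking $u=R\,\one_{|P_0-E|\leq1}w$ gives
\begin{equation}\label{eq:offshell}
\|(1-\Psi)R\|\leq Ch^{-1/10}.
\end{equation}

For (4), note that $\mathfrak E=(W-\widetilde W)+(\Sigma-\cS[G])+\Oh(h^\infty)$. By \eqref{eq:product} we have $(W-\widetilde W)\Psi=\Oh(h^\infty)$. We may thus insert $1-\Psi$ on both sides of $W-\widetilde W$, and \eqref{eq:sup} and \eqref{eq:offshell} give $\|R(W-\widetilde W)R\|\leq h$.

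By Theorem \ref{thm:local} and \eqref{eq:S1}, the operator $\Sigma-\cS[G]$ is $\Oh(\Gamma)$, and its real part is $\Oh(q\Gamma)$. Its imaginary part is $\Gamma\gamma-\cS[\Im G]$. The symbol of $\Phi-\Psi$ vanishes on the energy surface. Hence \eqref{eq:ldos} and the Cauchy--Schwarz inequality for the form $\Im G\geq0$ show that the kernels of $\Phi(\Im G)\Phi$ and $\Psi(\Im G)\Psi$ differ by $\Oh(q^{1/2}h^{-n})$. Now \eqref{eq:S1}, \eqref{eq:S3} and \eqref{eq:ldos} give
\[
\Psi(\Sigma-\cS[G])\Psi=\Oh(q^{1/2}\Gamma).
\]
With \eqref{eq:offshell} we conclude that $\|R(\Sigma-\cS[G])R\|\leq Cq^{1/2}+Ch^{-1/10}\Gamma^{1/2}$.
\end{proof}

\subsection{Operator norm estimates}\label{subsec:norm}
The free counterpart of $\widetilde W$ is $\cL+\cL^*$, where $\cL=\sum_iW_i\otimes l_i$. We write $B$ for $B\otimes1$. Then
\begin{equation}\label{eq:fock}
\cL^*B\cL=\cS[B].
\end{equation}
The next lemma is the only place where we use that $a$ is anisotropic. It says that the gain or loss caused by $\zeta A$ in one scattering event is essentially of second order in $\zeta$.

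\begin{lem}\label{lem:H}
W.o.p., $1+G\cL$ and $1+G^*\cL$ are invertible, with inverses of norm at most $C/\eps$.
\end{lem}

\begin{proof}
The two cases are symmetric, and we treat the first one. Put $J=\sigma\Psi G\Psi$. We reduce the claim to an estimate for the positive kernel $|J(x,y)|^2$, which we then prove in $L^m$ for $m=\lh$.

\smallskip\noindent
\textbf{Step 0.}\quad By \eqref{eq:fock} and \eqref{eq:S2},
\[
\|(G-\Psi G\Psi)\cL\|^2\leq\sigma^2\sup_y\big\|G(\Phi-\Psi)\delta_y+(1-\Psi)G\Psi\delta_y\big\|^2\leq Cq .
\]
Here we used \eqref{eq:ward} and \eqref{eq:ldos} for the first summand, and Lemma \ref{lem:prep}(3) for the second. Since $q^{1/2}\ll\eps$, it suffices to prove
\begin{equation}\label{eq:powers}
\|(\Psi G\Psi\cL)^j\|^2\leq C(1-c\eps)^j,\qquad j\geq1 .
\end{equation}
By \eqref{eq:fock}, the left hand side is the norm of the $j$-th iterate of the order preserving map $B\mapsto\sigma^{-2}\cS[J^*BJ]$, applied to the identity. Define
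\[
\mathcal Mf(y)=\gamma(y)^{-1}\int|J(x,y)|^2\gamma(x)f(x)\,dx .
\]
By \eqref{eq:S2} and induction, that iterate is at most $\Phi f_j\Phi$, where $f_j$ is the function $\gamma\,\mathcal M^j(1/\gamma)$. So we have to bound $\mathcal M^j$ on $L^\infty$.

\smallskip\noindent
\textbf{Step 1.}\quad We claim that, uniformly on $M$,
\begin{equation}\label{eq:rows}
\diag(J^*DJ)=\gamma+\Oh(q),\qquad\diag(AJ^*DJ)=\Oh(q),\qquad\diag(AJ^*DJA)=\Oh(1),
\end{equation}
and that the same holds with $J$ and $J^*$ interchanged. Indeed, by Lemma \ref{lem:prep}(3), removing the two factors $\Psi$ next to $D$ causes an error $\Oh(h^{-1/10}\Gamma^{1/2})$. After that we apply \eqref{eq:ward} and \eqref{eq:ldos}. The middle identity holds because $a$ is anisotropic.

In particular, all rows and columns of the kernels of $J$, $JA$ and $AJ$ have $L^2$ norm at most $C$. Those of $J$ have $L^2$ norm at least $c$.

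\smallskip\noindent
\textbf{Step 2.}\quad Let $f,g\geq0$ satisfy $\int\gamma^2f^2=\int\gamma^2g^2=1$, and put
\[
d\pi=\gamma(x)\gamma(y)|J(x,y)|^2\,dx\,dy,\qquad\mathcal E=\int\big(f(x)-g(y)\big)^2\,d\pi .
\]
Since $\gamma=D-\eps-(\Im\zeta)A$, Step 1 gives
\[
\int f(x)^2\,d\pi=\int\gamma f^2\diag(J\gamma J^*)\leq1+Cq-c\eps+\beta|I|,
\]
where
\[
I=\iint\gamma(x)f(x)^2J(x,y)\overline{(JA)(x,y)}\,dx\,dy .
\]
Replace $f(x)^2$ by $g(y)^2$ in $I$. By the Cauchy--Schwarz inequality and Step 1, the error is at most
\[
C\mathcal E^{1/2}\Big(\iint\big(f(x)+g(y)\big)^2|(JA)(x,y)|^2\,dx\,dy\Big)^{1/2}\leq C\mathcal E^{1/2}.
\]
The new integral equals $\int g^2\diag(AJ^*\gamma J)$. It is $\Oh(\beta)$ by \eqref{eq:rows}, because $\|\gamma-D\|\leq C\beta$. Therefore
\begin{equation}\label{eq:marginal}
\int f(x)^2\,d\pi\leq1-c\eps+C\beta^2+C\beta\,\mathcal E^{1/2}.
\end{equation}
Interchanging $J$ and $J^*$, we get the same bound for $\int g(y)^2\,d\pi$.

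\smallskip\noindent
\textbf{Step 3.}\quad Let $m=\lh$. The inequality between arithmetic and geometric means gives the following refinement of Young's inequality \cite{KM}:
\[
f^{2/m}g^{2-2/m}\leq\tfrac2mfg+\big(1-\tfrac2m\big)g^2=\tfrac1mf^2+\big(1-\tfrac1m\big)g^2-\tfrac1m(f-g)^2 .
\]
We integrate this against $\pi$. By \eqref{eq:marginal} and $C\beta\mathcal E^{1/2}\leq\mathcal E/m+C^2m\beta^2$,
\[
\int f(x)^{2/m}g(y)^{2-2/m}\,d\pi\leq1-c\eps+Cm\beta^2\leq1-c\eps/2 .
\]
By duality, $\mathcal M$ has norm at most $1-c\eps/2$ on $L^m(\gamma^2dx)$.

The kernel of $\mathcal M$ has bounded row integrals and is at most $h^{-C}$ pointwise. By H\"older's inequality, $\mathcal M$ maps $L^m$ to $L^\infty$ with norm at most $Ch^{-C/m}\leq C$. Thus $\|\mathcal M^j\|_{L^\infty\to L^\infty}\leq C(1-c\eps/2)^j$, which proves \eqref{eq:powers}.
\end{proof}

We can now prove that all states in a thin window are isotropic. In the statement, $\Prob$ is the unconditioned probability, and $\Pi_{h,E}$ is the spectral projection of $P(h)$ onto $[E-h^{2s+3/2},E+h^{2s+3/2}]$.

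\begin{thm}\label{thm:iso}
For every real anisotropic $a\in C_c^\infty(T^*M)$, uniformly for $|E|\leq K$,
\[
\Prob\Big(V_h\text{ is $K$-admissible at energy $E$, and }\|\Pi_{h,E}\Op(a)\Pi_{h,E}\|>q^{1/300}\Big)=\Oh(h^\infty).
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:decomp}(3), we may condition on a $2K$-admissible $V_*$ as before. Fix $\zeta$ with $|\zeta|\leq\beta$. We also fix $\theta$ and $V_r$ such that Lemma \ref{lem:prep}(1),(2) and Lemma \ref{lem:H} hold; these statements do not involve $W$. In Step 1 we invert the free model. In Steps 2 and 3 we transfer the result to $H(\zeta)$, and in Step 4 we differentiate in $\zeta$.

\smallskip\noindent
\textbf{Step 1.}\quad Put $Y_i=RW_iR$, and consider
\[
Z=1+\widehat G\Big(R\cS[G]R+\sum_i\omega_i'Y_i\Big),\qquad Z_{\rm free}=1+\widehat GR\big(\cS[G]+\cL+\cL^*\big)R .
\]
By \eqref{eq:fock},
\[
Z_{\rm free}=R^{-1}(1+G\cL^*)(1+G\cL)R .
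\]
By Lemma \ref{lem:H}, the operators $1+G\cL$ and $1+\cL^*G=(1+G^*\cL)^*$ are invertible, and hence so is $1+G\cL^*$. We have
\begin{align*}
R^{-1}(1+G\cL)^{-1}R&=1-\widehat G\,(R\cL)(1+G\cL)^{-1}R,\\
R^{-1}(1+G\cL^*)^{-1}R&=1-\widehat G\,R\,(1+\cL^*G)^{-1}(R\cL)^* .
\end{align*}
By \eqref{eq:S2} and Lemma \ref{lem:prep}(2), $\|R\cL\|^2=\|\cS[R^2]\|\leq C\Gamma\lh$. Since $\|R\|^2\leq C/\Gamma$, it follows that
\begin{equation}\label{eq:Zfree}
\|Z_{\rm free}^{-1}\|\leq C\eps^{-2}\lh,\qquad\Big\|\sum_iY_i^2\Big\|=\|R\cS[R^2]R\|\leq C\lh .
\end{equation}

\smallskip\noindent
\textbf{Step 2.}\quad The Gram matrix
\[
\tr(Y_iY_j)=\iint w_i(x)|\cN(x,y)|^2w_j(y)\,dx\,dy
\]
is real and symmetric. An orthogonal change of the finitely many non-zero $w_i$ affects neither the law of $W$ nor $\cS$, so Step 1 remains valid. We may therefore assume that the Gram matrix is diagonal, with entries $\nu_i\geq0$. We claim that
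\begin{equation}\label{eq:nu}
\Big\|\sum_i\nu_iY_i^2\Big\|\leq Cq^{1/2}\lh^3 .
\end{equation}
Indeed, $\sum_i\nu_iY_i^2=R\Phi(\widetilde\cC\odot\cN)\Phi R$, where
\[
\widetilde\cC(x,y)=\sum_i\nu_iw_i(x)w_i(y)=\iint\cC_W(x,x')|\cN(x',y')|^2\cC_W(y',y)\,dx'\,dy' .
\]
We have $\int|\cN(x,y)|^2dy\leq\|\cN\|\,\cN(x,x)\leq C\sigma^{-2}\lh$ and $\int|\cC_W(x,y)|\,dy\leq C\sigma^2$. Together with Lemma \ref{lem:prep}(2), this gives
\[
\int|\widetilde\cC(x,y)|\,dy\leq C\sigma^2\lh,\qquad|\widetilde\cC(x,y)|\leq C\Gamma^2\lh^2 .
\]
If $d(x,y)\geq hq^{-2/n}$, then $|\cN(x,y)|\leq Cq^{1/2}h^{-n}\lh$. The remaining points $y$ fill a volume $\Oh(h^nq^{-2})$. Thus
\[
\int|\widetilde\cC(x,y)\cN(x,y)|\,dy\leq C\big(\Gamma q^{1/2}+\Gamma^2q^{-2}\big)\lh^3 ,
\]
and \eqref{eq:nu} follows from Schur's test.

\smallskip\noindent
\textbf{Step 3.}\quad Let $\mathcal V$ be the range of $R\Phi$. It has dimension $\Oh(h^{-n})$. The operators $Y_i$ and $R\cS[G]R$ map into $\mathcal V$ and vanish on $\mathcal V^\perp$. Hence $Z$ and $Z_{\rm free}$ are block triangular and act as the identity on $\mathcal V^\perp$. Each of them is invertible if and only if its compression to $\mathcal V$ is. Let $Z^{\mathcal V}$ be the compression of $Z$, and consider the Gaussian matrix
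\[
X=\begin{pmatrix}0&Z^{\mathcal V}\\(Z^{\mathcal V})^*&0\end{pmatrix}.
\]
By \eqref{eq:Zfree}, the spectrum of $X_{\rm free}$ has distance at least $c\eps^2/\lh$ from $0$.

Write $X=X'+X''$, where $X'$ collects the random terms with $\nu_i>q^{1/4}$. By \eqref{eq:nu} and $\|\widehat G\|\leq C$, we have $\mathsf s(X')\leq Cq^{1/8}\lh^{3/2}$. The $Y_i$ are orthogonal for the Hilbert--Schmidt product, so $\mathsf v(X'')\leq Cq^{1/8}$. By \eqref{eq:Zfree}, $\mathsf s(X'')\leq C\lh^{1/2}$.

We apply the first part of Theorem \ref{thm:free} to $X''$ and the norm bounds to $X'$ and $X'_{\rm free}$, with $t=\lh$. It follows that w.o.p.\ the spectrum of $X$ lies within distance $Cq^{1/16}\lh$ of that of $X_{\rm free}$. Since $\eps^2=q^{3/100}$, we conclude that $\|(Z^{\mathcal V})^{-1}\|\leq C\eps^{-2}\lh$.

The norm bound also gives $\|Z\|\leq C\lh^2$ w.o.p., so $\|Z^{-1}\|\leq C\eps^{-2}\lh^3$. By Lemma \ref{lem:prep}(4),
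\[
R^{-1}GH(\zeta)R=Z+\Oh(q^{1/2}).
\]
Hence w.o.p.\ $H(\zeta)$ is invertible, with
\[
\|H(\zeta)^{-1}\|=\big\|R\,(Z+\Oh(q^{1/2}))^{-1}\widehat GR\big\|\leq(q\Gamma)^{-1}.
\]

\smallskip\noindent
\textbf{Step 4.}\quad We apply the last estimate to the points of a $q^2$-net. It follows that w.o.p.\ $H(\zeta)^{-1}$ is holomorphic on the whole disc $|\zeta|\leq\beta$, with norm at most $2(q\Gamma)^{-1}$. For real $\zeta$, self-adjointness gives the better bound $(\eps\Gamma)^{-1}$.

The function $\log\|H(\zeta)^{-1}\|$ is subharmonic. In either half-disc, the harmonic measure of the circular arc at $\zeta$ is $\Oh(|\zeta|/\beta)$. Therefore
\[
\|H(\zeta)^{-1}\|\leq\frac C{\eps\Gamma}\qquad\text{for }|\zeta|\leq\frac\beta{\lh}.
\]
Cauchy's estimate for the derivative at $\zeta=0$ gives
\[
\Gamma\,\|H(0)^{-1}AH(0)^{-1}\|\leq\frac{C\lh}{\beta\eps\Gamma}.
\]
Since $h^{2s+3/2}\leq\eps\Gamma$, we have $\|H(0)\Pi_{h,E}\|\leq2\eps\Gamma$. We obtain
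\[
\|\Pi_{h,E}A\Pi_{h,E}\|\leq C\frac\eps\beta\lh=Cq^{1/200}\lh\leq q^{1/300}.\qedhere
\]
\end{proof}

\subsection{Equidistribution and trace formula}
We return to the model \eqref{eq:model}, in which one sample $\omega$ serves for all $h$.

\begin{thm}\label{thm:que}
Assume \eqref{eq:standing}. Almost surely, for every compact interval $I\subset(\max V,\infty)$ and every compact set $\mathcal X\subset T^*M$, there are $\delta,C,N,h_0>0$ with the following property. If $h\leq h_0$, $E\in I$, and $u\in H^2(M)$ satisfies
\[
\|u\|=1,\qquad\|(P(h)-E)u\|\leq h^{2s+2},
\]
then for all smooth $b$ supported in $\mathcal X$,
\[
\Big|\langle\Op(b)u,u\rangle-\int b\,d\mu_E\Big|\leq Ch^\delta\|b\|_{C^N}.
\]
\end{thm}

\begin{proof}
We first make Theorem \ref{thm:iso} uniform in the symbol, and then in $h$ and $E$. In the last step we reduce a general symbol to an anisotropic one.

\smallskip\noindent
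\textbf{Step 1.}\quad Fix an integer $K$, and write $q^{1/300}=h^{2\delta_1}$. Let $\mathcal A$ be the Fr\'echet space of real anisotropic symbols supported in $|\xi|\leq2L$. Let $\mathcal G_{h,E}$ be the event that $V_h$ is $K$-admissible at energy $E$. For fixed $m\geq1$, the expression
\[
\sup_{0<h\leq1,\ |E|\leq K}h^{-2\delta_1}\Big(\E\,\one_{\mathcal G_{h,E}}\|\Pi_{h,E}\Op(a)\Pi_{h,E}\|^m\Big)^{1/m}
\]
is a supremum of continuous seminorms in $a$. It is finite for every real anisotropic $a$ by Theorem \ref{thm:iso}. By the Banach--Steinhaus theorem, it is at most $C\|a\|_{C^{N_1}}$ for all such $a$ supported in $|\xi|\leq3L$.

Expand $a\in\mathcal A$ in local Fourier series, and subtract from each term its spherical mean. For $N_2$ large, this gives $a=\sum_jc_j(a)a_j$ with fixed real anisotropic symbols $a_j$ supported in $|\xi|\leq3L$, where $\sum_j\|a_j\|_{C^{N_1}}<\infty$ and $|c_j(a)|\leq C\|a\|_{C^{N_2}}$. Put
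\[
\Xi(h,E)=\sup\big\{\|\Pi_{h,E}\Op(a)\Pi_{h,E}\|:\ a\in\mathcal A,\ \|a\|_{C^{N_2}}\leq1\big\}.
\]
The inequalities of Minkowski and Markov then give
\begin{equation}\label{eq:Xi}
\Prob\big(\mathcal G_{h,E}\text{ and }\Xi(h,E)>h^{\delta_1}\big)\leq Ch^{\delta_1m}.
\end{equation}

\smallskip\noindent
\textbf{Step 2.}\quad Put $h_j=j^{-1/(2s+2)}$, and take $m=3(2s+2)/\delta_1$. We apply \eqref{eq:Xi} and the Borel--Cantelli lemma. Almost surely, for every integer $K$ and all large $j$, we have $\Xi(h_j,E')\leq h_j^{\delta_1}$ for all $E'\in j^{-1}\Z\cap[-K,K]$ at which $V_{h_j}$ is $K$-admissible.

Fix such a sample with $V_\omega\in C^2(M)$; from now on constants may depend on it. Given $I$ and $\mathcal X$, choose $K$ so large that $\mathcal X\subset\{|\xi|\leq L\}$, that $I\subset(-K,K)$, and that $V_h$ is $K$-admissible at all energies near $I$ for small $h$.

Let $h,E,u$ be as in the theorem, and let $h_j,E'$ be the nearest grid values. Then $|h/h_j-1|+|E-E'|\leq Ch^{2s+2}$. Since $\|h^2\Delta u\|\leq C$, we get $\|(P(h_j)-E')u\|\leq Ch^{2s+2}$, and so $\|u-\Pi_{h_j,E'}u\|\leq Ch^{1/2}$. After increasing $N_2$, we also have $\|\Op(a)-\mathrm{Op}_{h_j}(a)\|\leq Ch\|a\|_{C^{N_2}}$. Hence
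\begin{equation}\label{eq:isou}
|\langle\Op(a)u,u\rangle|\leq Ch^{\delta_1}\|a\|_{C^{N_2}}\qquad\text{for all }a\in\mathcal A .
\end{equation}
Moreover, $[V_h,\Psi]=\Oh(h)$ gives $(P(h)-E)(1-\Psi)u=\Oh(h)$. As $|V_h-E|\leq2K$ and $L^2=16K$, this implies
\begin{equation}\label{eq:high}
\|(1-h^2\Delta)(1-\Psi)u\|\leq Ch .
\end{equation}

\smallskip\noindent
\textbf{Step 3.}\quad We may assume that $b$ is real and $\|b\|_{C^N}\leq1$, with $N$ large. Let $\vartheta>0$ be small, and let $U$ be a mollification of $V_h$ at scale $h^\vartheta$. Then $\|U-V_h\|_{C^1}\leq Ch^\vartheta$ and $\|U\|_{C^j}\leq C_jh^{-j\vartheta}$. Put $p_U=|\xi|^2+U$ and $k=(E-U)^{1/2}$.

Let $f(x)$ be the mean of $b$ over the sphere $|\xi|=k(x)$ in $T_x^*M$. The Liouville average of $b$ on $p_U^{-1}(E)$ is
\[
\bar b=\int_Mfk^{n-2}\Big/\int_Mk^{n-2}.
\]
It differs from $\int b\,d\mu_E$ by $\Oh(\|U-V\|_\infty)$, which is bounded by a positive power of $h$.

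Since $M$ is connected, we can define the vector field
\[
X=\tfrac n2\,k^{-n}\,\nabla\Delta^{-1}\big((f-\bar b)k^{n-2}\big).
\]
The Poisson bracket $\{p_U,\xi(X)\}=2\nabla X(\xi,\xi)-X(U)$ has, on the sphere $|\xi|=k(x)$, the mean
\[
\tfrac2nk^2\dv X+X(k^2)=\tfrac2nk^{2-n}\dv(k^nX)=f-\bar b .
\]
Thus the spherical mean of $b-\bar b-\{p_U,\xi(X)\}$ vanishes on $p_U^{-1}(E)$, and
\begin{equation}\label{eq:cohom}
b=\bar b+a+(p_U-E)\,r+\{p_U,\xi(X)\}
\end{equation}
with an anisotropic symbol $a$ and a smooth function $r$. The field $X$, its divergence, and the restriction of $r$ to $|\xi|\leq2L$ are bounded uniformly in $h$. The finitely many derivatives of $a,r,X$ needed below are $\Oh(h^{-N_3\vartheta})$ on that set, where $N_3$ does not depend on $\vartheta$.

Multiply \eqref{eq:cohom} by $\chi(|\xi|/L)$, which does not change $b$. Then quantize and take the expectation in the state $u$. By \eqref{eq:high}, the first term gives $\bar b+\Oh(h)$. By \eqref{eq:isou}, the second gives $\Oh(h^{\delta_1-N_3\vartheta})$. The third gives $\Oh(h^\vartheta)$ for small $\vartheta$, because $(-h^2\Delta+U-E)u=\Oh(h^\vartheta)$.

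For the last term, put $\widehat X=\frac hi(X+\frac12\dv X)$. By \eqref{eq:high}, up to $\Oh(h^{1/2})$ this term is the expectation of
\[
\tfrac ih[-h^2\Delta+U,\widehat X]=\tfrac ih[P(h)-E,\widehat X]+X(V_h-U).
\]
This expectation is $\Oh(h^{2s+1})+\Oh(h^\vartheta)$. Choosing $\vartheta$ small enough completes the proof.
\end{proof}

\begin{cor}[Trace formula for arbitrary windows, and small scales]\label{cor:trace}
Assume \eqref{eq:standing}. Almost surely, the following holds for every compact interval $I\subset(\max V,\infty)$.
\begin{enumerate}
\item Let $b\in C_c^\infty(T^*M)$ and $E\in I$. There is $\delta>0$ such that for arbitrary functions $\rho_h\geq0$ supported in $I\cap[E-r_h,E+r_h]$,
\[
\tr\big[\Op(b)\,\rho_h(P(h))\big]=\Big(\int b\,d\mu_E+\Oh(h^\delta+r_h)\Big)\tr\rho_h(P(h)).
\]
\item There is $\delta'>0$ such that for all normalized eigenfunctions $u$ of $P(h)$ with eigenvalue $E\in I$, and all balls $\mathcal B\subset M$ of radius $h^{\delta'}$,
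\[
\int_{\mathcal B}|u|^2=\big(1+\Oh(h^{\delta'})\big)\,\frac{\int_{\mathcal B}(E-V)^{(n-2)/2}}{\int_M(E-V)^{(n-2)/2}} .
\]
\end{enumerate}
\end{cor}

\begin{proof}
For (1), evaluate the trace in an eigenbasis and apply Theorem \ref{thm:que} to each term. The average $\int b\,d\mu_E$ is Lipschitz in $E\in I$.

For (2), approximate $\one_{\mathcal B}$ from above and below by smooth functions $f$ with a transition layer of width $h^{2\delta'}$, so that $\|f\|_{C^N}\leq Ch^{-2N\delta'}$. Apply Theorem \ref{thm:que} to $b=f(x)\chi(|\xi|/L)$, with $L$ as in \eqref{eq:high}. We may assume $\delta\leq1$. Relative to the volume of $\mathcal B$, the error is $\Oh(h^{\delta'}+h^{\delta-(2N+n)\delta'})$. It suffices to take $\delta'=\delta/(2N+n+1)$.
\end{proof}

\end{document}
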